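\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}

\title{Cubic equations with $h$-invariant at least ten}
\author{Claude}
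\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula, with a power saving, for the integer zeros of any cubic polynomial whose cubic part has $h$-invariant at least $10$. Such a polynomial has an integer zero unless there is a congruence obstruction, and this is false for $h$-invariant $9$. The previous threshold was $14$, due to Bernert. We also bound the least solution polynomially in the height of the coefficients, with an exponent independent of the number of variables, and we obtain a bound of the same kind for the least non-trivial zero of any cubic form in ten variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi\in\Z[x_1,\dots,x_n]$ be a polynomial of degree $3$ with cubic part $C$, and let $M\ge2$ be a bound for the absolute values of its coefficients. We ask when the equation $\phi(\x)=0$ has integer solutions, how many there are, and how small they can be taken. An obvious requirement is the \emph{Necessary Congruence Condition} (NCC): $\phi$ must have a zero modulo every prime power.

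Watson observed that the NCC is not sufficient, however large $n$ may be (see \cite[\S1]{BHB}). The classical way to exclude his examples is through the invariant $h(C)$, the least $h$ for which $C=L_1Q_1+\dots+L_hQ_h$ with rational linear forms $L_i$ and quadratic forms $Q_i$. This is also the least codimension of a rational subspace on which $C$ vanishes. Davenport and Lewis \cite{DL} proved that the NCC implies solubility if $h(C)\ge17$, and Pleasants \cite{Pl} lowered the bound to $16$. Building on Heath-Brown's work on cubic forms \cite{HB14}, Bernert \cite{Be} obtained solubility, together with an asymptotic formula in a suitable box, for non-degenerate $\phi$ with $h(C)\ge14$.

For non-singular $C$, ten variables suffice, by work of Heath-Brown \cite{HB10} and of Browning and Heath-Brown \cite{BHB}. Very recently, Bonolis, Browning, Glas and Wang \cite{BBGW} proved that every cubic form in ten variables has a non-trivial zero. They establish an asymptotic formula under the assumption that there is no such zero, which is a contradiction, and they ask for the weakest conditions under which an asymptotic formula can be proved.

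We show that $h(C)\ge10$ is enough, for all $n$ and with arbitrary terms of lower degree. For a box $\mathcal B\subset\R^n$ put
\[N(P)=\#\{\x\in\Z^n\cap P\mathcal B:\phi(\x)=0\}.\]
After rescaling $P$ we may suppose that $\mathcal B\subset[-1,1]^n$.

\begin{theorem}\label{thm.main}
There are $\delta=\delta(n)>0$ and $A=A(n)$ with the following property. If $h(C)\ge10$ and $\mathcal B\subset[-1,1]^n$ is any box, then
\[N(P)=\mathfrak S\,\mathfrak I\,P^{n-3}+O_n(P^{n-3-\delta})\qquad(P\ge M^A).\]
The singular series $\mathfrak S$ converges absolutely, and it is positive if the NCC holds. The singular integral $\mathfrak I$ is positive if the interior of $\mathcal B$ contains a non-singular zero of $C$. In particular, the NCC implies that $\phi$ has infinitely many integer zeros.
\end{theorem}

The number $10$ cannot be lowered in this theorem. Let $G(x,y,z)=x^3+2y^3+4z^3-6xyz$ be the norm form of $\Q(\sqrt[3]2)$, in which $7$ is inert, and let
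\[\phi=G(2x_1+1,x_2,x_3)+7G(x_4,x_5,x_6)+49G(x_7,x_8,x_9).\]
The cubic part has no non-trivial $7$-adic zero, so $h(C)=9$. The only rational zero of $\phi$ is $(-\frac12,0,\dots,0)$, and so there is no integer zero. But this point lies in $\Z_p^9$ for odd $p$, and $1+7x_4^3=0$ is soluble in $\Z_2$, so the NCC holds.

Watson proved that the NCC implies solubility for non-degenerate $\phi$ with $n\ge15$ and $4\le h(C)\le n-3$ (see \cite[\S1]{Be}). Theorem \ref{thm.main} removes the upper bound on $h(C)$ from this result. Bernert had removed it for $n\ge16$.

For $h(C)\ge14$, Bernert also found a solution of size $O(M^{6407n^2})$. We obtain a polynomial bound in the whole range of Theorem \ref{thm.main}, and the exponent no longer depends on $n$.

\begin{theorem}\label{thm.small}
There is an absolute constant $A$ such that every $\phi$ which satisfies the NCC and has $h(C)\ge10$ has an integer zero with $\max_i|x_i|\le(nM)^A$.
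\end{theorem}

For arbitrary cubic forms, polynomial bounds for the least zero are due to Browning, Dietmann and Elliott \cite{BDE} when $n\ge17$, and to Bernert \cite{Be} and Xiao and Li \cite{XL} when $n\ge14$. Here too we reach the optimal number of variables.

\begin{theorem}\label{thm.hom}
There is an absolute constant $A$ such that every integral cubic form in $n\ge10$ variables, with coefficients at most $M$ in absolute value, has a non-trivial integer zero with $\max_i|x_i|\le M^A$.
\end{theorem}

Our proofs use compactness arguments and give no numerical value for $A$. In this respect they do not supersede the explicit bounds just mentioned.

No result of \cite{BBGW} is used below, but the main ingredients of our argument all occur in that paper. They are Kloosterman's form of the circle method, Kempf's theorem as a source of geometric information, a stratification of the exponential sums by conormal varieties together with a study of the rational points on the strata, a stratified geometric sieve, and Heath-Brown's average over square-full moduli. Three features allow us to treat the $h$-invariant in any number of variables. The first is the inequality in Lemma \ref{lem.strata}(c), which controls the rational points on all strata at once. The second is an auxiliary prime, which separates these points from the powerful part of the modulus. The third is Lemma \ref{lem.poisson}, which treats the powerful part and the real place together and so permits an arbitrary box.

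\subsection*{Notation}
We write $e(t)=e^{2\pi it}$, $e_q(t)=e(t/q)$ and $|\x|=\max_i|x_i|$. The relation $q\sim R$ means $R\le q<2R$, and $\rad(q)$ is the product of the primes dividing $q$. The symbol $\E_\x$ denotes the mean of a periodic function on $\Z^n$, and $\|g\|_2^2=\E_\x|g(\x)|^2$. The Hessian matrices of $C$ and $\phi$ are $H(\x)$ and $H_\phi(\x)$.

Implied constants may depend on $n$ and on the small positive number $\eps$, but never on $\phi$. The letter $A$ denotes a large constant depending on $n$. Both $\eps$ and $A$ may change from line to line. We assume $n\ge10$ throughout.

\subsection*{Setup}
Let $w\ge0$ be a smooth function supported in $[-2,2]^n$ whose derivatives of order $m$ are $O_m(Z^m)$, for some $Z\ge1$. We study
\[N_w(P)=\sum_{\phi(\x)=0}w(\x/P).\]
Put $Q=(MP^3)^{1/2}$ and $\psi(\xi)=Q^{-2}\phi(P\xi)$, so that the coefficients of $\psi$ are bounded by $1$. The delta method, in the form given by Heath-Brown \cite[Theorem 1]{HBd}, and Poisson summation yield
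\begin{equation}\label{eq.delta}
N_w(P)=c_QM^{-1}P^{n-3}\sum_{q\ll Q}\sum_{\bv\in\Z^n}f_q(\bv)J_{q/Q}(P\bv/q),
\end{equation}
where $c_Q=1+O(Q^{-1})$ and
\[f_q(\bv)=\sum_{a\in(\Z/q\Z)^*}\E_\x\, e_q(a\phi(\x)+\bv\cdot\x),\qquad
J_\lambda(\bu)=\int w(\xi)\,\mathfrak h(\lambda,\psi(\xi))\,e(-\bu\cdot\xi)\,d\xi.\]
For $\lambda,y\ll1$ the kernel satisfies $\partial_y^m\mathfrak h(\lambda,y)\ll_{m,B}\lambda^{-1-m}(1+|y|/\lambda)^{-B}$ for all $m,B\ge0$. Moreover $\int\chi(y)\mathfrak h(\lambda,y)\,dy=\chi(0)+O_\chi(\lambda)$ for $\chi\in C_c^\infty(\R)$; see \cite[Lemmas 5 and 9]{HBd}. Fix $\chi$ equal to $1$ on a sufficiently long interval around $0$, and let $\kappa_\lambda$ be the Fourier transform of $\chi\,\mathfrak h(\lambda,\cdot)$. Then
\begin{gather}
J_\lambda(\bu)=\int\kappa_\lambda(\theta)\int w(\xi)e(\theta\psi(\xi)-\bu\cdot\xi)\,d\xi\,d\theta,\label{eq.J}\\
\kappa_\lambda^{(m)}(\theta)\ll_{m,B}\lambda^m(1+\lambda|\theta|)^{-B},\qquad\kappa_\lambda(0)=1+O(\lambda).\label{eq.kappa}
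\end{gather}

The singular series is $\mathfrak S=\sum_qf_q(\0)$. We work with the truncations
\[\mathfrak S(P)=\prod_p\sum_{\nu\ge0,\ p^\nu\le P}f_{p^\nu}(\0),\qquad
\mathfrak I_w(P)=\int_{-P}^P\Big(1-\frac{|\theta|}P\Big)\int w(\xi)e(\theta C(\xi))\,d\xi\,d\theta.\]
The second expression makes sense for any bounded measurable $w$ of compact support. It is monotone in $w$, because the Fej\'er kernel is non-negative. The singular integral $\mathfrak I$ is its limit as $P\to\infty$ for $w=\1_{\mathcal B}$.

\section{Geometric conditions}

Until Section \ref{sec.uniform} we work over an arbitrary field $k$ of characteristic $0$. For a cubic form $F$ on a $k$-vector space $V$, let $h_k(F)$ be its $h$-invariant over $k$, let $F(\x,\y,\z)$ be its symmetric trilinear form, and let $\Sing F$ be the affine variety $\nabla F=\0$.

\subsection{Weights, singularities and the Hessian}
Choose coordinates over $\bar k$ and give them weights $a_i\ge0$ such that every monomial of $F$ has weight at least $1$. Let $\mu(F)$ be the least possible value of $\sum a_i$. There are only finitely many sets of monomials, so $\mu$ is a constructible function of $F$. Giving weight $1$ to the equation of a hyperplane $\Pi$, we see that $\mu(F)\le\mu(F|_\Pi)+1$.

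The number $3\mu$ is Derksen's $G$-stable rank \cite{De}, as adapted to forms by Kazhdan and Polishchuk \cite{KP}, and the next lemma is due to these authors.

\begin{lemma}\label{lem.kempf}
We have $h_k(F)\le3\mu(F)$.
\end{lemma}

\begin{proof}
Suppose that $3\mu(F)<h=h_k(F)$. Let $x_1,\dots,x_m$ be a basis of $V^*$, and consider the vector $(F^h\otimes1,x_1,\dots,x_m)$ in the representation
\[\big(\mathrm{Sym}^{3h}V^*\otimes(\det V^*)^{-3}\big)\oplus(V^*)^m\]
of $\mathrm{GL}(V)$. Take a one-parameter subgroup with weights $a_i$ on $V^*$, and let $a(F)$ be the least weight of a monomial of $F$. The subgroup drives our vector to zero exactly when all $a_i$ are positive and $h\,a(F)>3\sum a_i$. By assumption, such a subgroup exists over $\bar k$.

Kempf \cite[Corollary 4.3]{Ke} proved that, for a reductive group over a perfect field, a rational vector whose orbit closure contains zero is driven to zero by a rational one-parameter subgroup. So we may take the coordinates to be defined over $k$. Every monomial of $F$ contains a coordinate of weight at least $a(F)/3$, and there are fewer than $h$ such coordinates. Hence $h_k(F)<h$, which is absurd.
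\end{proof}

The following two estimates should be compared with \cite[Lemma 5.2]{DW} and \cite[Theorem 1.3]{BBGW}, which concern semistable systems and anisotropic forms, respectively.

\begin{lemma}\label{lem.mu}
(a) If $T,T'$ are subspaces with $F(T,T',T')=0$, then $2\mu(F)\le\codim T+\codim T'$.

(b) Let $S\subset\Sing F$ be an irreducible cone over $\bar k$, of codimension $c$ in $V$. Then $\mu(F)\le c/2$ if $S$ is linear, and $\mu(F)\le c-1$ otherwise.
\end{lemma}

\begin{proof}
(a) Choose a basis of $V$ containing bases of $T$ and $T'$. Give a coordinate weight $0$, $\frac12$ or $1$ according as its basis vector lies in both, one or neither of the two subspaces. A monomial of weight less than $1$ corresponds to two vectors in $T\cap T'$ and one in $T\cup T'$, so its coefficient vanishes.

(b) If $S$ is linear, then $F(V,S,S)=0$ and (a) applies. Otherwise take general points $\z_1,\z_2\in S$, with tangent spaces $T_1,T_2$. Then $\z_1\in T_1\setminus T_2$ and $\z_2\in T_2\setminus T_1$. Differentiating $F(\z,\z,V)=0$ along $S$ gives $F(\z,T_\z S,V)=0$. Differentiating $F(\z,\y,\y')=0$, where $\y,\y'$ are vector fields tangent to $S$, then gives $F(T_i,T_i,T_i)=0$. It follows that (a) applies to $T=T_1+T_2$ and $T'=(T_1\cap T_2)+\langle\z_1,\z_2\rangle$, whose codimensions add up to $2c-2$.
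\end{proof}

Next we recall the argument behind Davenport's geometric condition; compare \cite[Lemma 3]{DL}.

\begin{lemma}\label{lem.davenport}
Let $Y\subset\A^n_k$ be an irreducible variety of codimension $t$ on which $H$ has generic rank $\rho$. Then $h_{k(Y)}(C)\le t+\rho$ and $2\mu(C)\le t+\rho$.
\end{lemma}

\begin{proof}
At the generic point $\x$ of $Y$, let $T=T_\x Y$ and $T'=\ker H(\x)$. For $\y,\y'\in T'$, differentiate $H(\x)\y=\0$ along $Y$ and multiply by $\y'$. This gives $C(T,T',T')=0$. So $C$ vanishes on $T\cap T'$, and Lemma \ref{lem.mu}(a) applies.
\end{proof}

Call $C$ \emph{admissible} if $\mu(C)\ge10/3$ and $H$ has generic rank at least $10$. If $C$ is not admissible, then $h_k(C)\le9$. This follows from Lemma \ref{lem.kempf}, or from Lemma \ref{lem.davenport} with $Y=\A^n$ after specialising to a $k$-point.

\begin{lemma}\label{lem.admissible}
Let $C$ be admissible. In $\A^n$, the varieties
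\[\Sing C,\qquad\{\nabla\phi=\0\},\qquad\{\rk H_\phi\le\rho\},\qquad\{\phi=0,\ \rk H_\phi\le6\}\]
have codimension at least $5$, $5$, $7-\rho$ and $2$, respectively. For every hyperplane $\Pi$, the variety $\Sing(C|_\Pi)$ has codimension at least $5$ in $\A^n$, and it contains no linear space of codimension $5$ in $\A^n$.
\end{lemma}

\begin{proof}
On passing to the points at infinity we may suppose that $\phi=C$. The claims about singular loci follow from Lemma \ref{lem.mu}(b), since $\mu(C)\ge10/3$ and $\mu(C|_\Pi)\ge7/3$. The bound $7-\rho$ follows from Lemma \ref{lem.davenport}. Finally, $C$ is absolutely irreducible because $\codim\Sing C>2$. If $H$ had rank at most $6$ on $C=0$, then $C^4$ would divide all $10\times10$ minors of $H$. These have degree $10$, so they would vanish.
\end{proof}

\subsection{A stratification of the dual space}\label{sec.strata}
Let $C$ be admissible, and let $X\subset\PP^n$ be the closure of $\phi=0$. It is geometrically integral. We write $\bX=(x_0,\x)$ for the coordinates, $\bw=(t,\bv)$ for the dual coordinates, and $\Pi_\bw$ for the hyperplane $\bw\cdot\bX=0$.

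By Hironaka's theorem, $X$ has a projective resolution which is an isomorphism over the smooth locus. Resolve the singular locus of $X$ and its preimage in the same way, and continue. The dimensions decrease, so we obtain finitely many morphisms $\pi_\alpha:X_\alpha\to X$ from smooth projective varieties. All but the first have their image in the singular locus of $X$.

Call $z\in X_\alpha$ \emph{critical} for $\bw\ne\0$ if the pullback of the linear form $\bw$ vanishes to order at least $2$ at $z$. Let $\mathcal N_\bw\subset\A^{n+1}$ be the cone over the images of all critical points, including the origin. These cones are the fibres of a closed set $\mathcal N$ of pairs $(\bX,\bw)$. Let $\mathcal L\subset\A^n\times(\A^n\setminus\{\0\})$ be the closure of
\[\{(\x,\bv):(0,\x)\in\mathcal N_{(t,\bv)}\text{ for some }t\},\]
and let $\mathcal L_\bv$ be its fibre over $\bv$. We put
\[\sigma(\bv)=n-\dim\mathcal L_\bv,\qquad Y_j=\{\bv\ne\0:\sigma(\bv)\le j\}\cup\{\0\}.\]
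Since $\mathcal L$ is stable under scaling $\x$ and $\bv$ separately, the $Y_j$ are closed cones, and $Y_n=\A^n$.

\begin{lemma}\label{lem.strata}
(a) Let $\bv\ne\0$. Then $\dim\mathcal N_{(t,\bv)}\le n+1-\sigma(\bv)$ for all $t$. For all but finitely many $t$, the cone $\mathcal N_{(t,\bv)}$ lies in $x_0=0$ and has dimension at most $n-\sigma(\bv)$.

(b) We have $Y_4=\{\0\}$, $\dim Y_5\le4$, and $\dim Y_j\le j$ for all $j$.

(c) If $Y\subset Y_j$ is an irreducible variety of dimension $e\ge1$, then $h_{k(Y)}(C)\le3j-2e$.
\end{lemma}

\begin{proof}
Say that a $1$-form vanishes on a constructible set if it restricts to zero on every smooth locally closed subvariety of that set. By generic smoothness, this can be checked after pulling back along a surjective morphism. It also passes to the closure, as one sees by pulling back to a resolution of the closure.

Consider the variety of triples $(z,\bX,\bw)$ with $z$ critical for $\bw$ and $\bX$ on the line $\pi_\alpha(z)$. On it we have $\bw\cdot\bX=0$ and $\bw\cdot d\bX=0$. Therefore $\bX\cdot d\bw=x_0\,dt+\x\cdot d\bv$ vanishes on $\mathcal N$, and $\x\cdot d\bv$ vanishes on $\mathcal L$. If $\bv$ is fixed, then $dt$ vanishes on the part of $\mathcal N$ where $x_0\ne0$, so $t$ takes only finitely many values there. Since $\mathcal N_{(t,\bv)}\cap\{x_0=0\}\subset\mathcal L_\bv$, this proves (a).

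A non-zero point of $\mathcal N_\bw$ represents a point of $X\cap\Pi_\bw$ at which $X$ is singular or tangent to $\Pi_\bw$. Thus on $\mathcal L$ we have $\bv\cdot\x=0$ and $\nabla C(\x)\in\langle\bv\rangle$. In other words, $\mathcal L_\bv\subset\Sing(C|_{\bv^\perp})$. Lemma \ref{lem.admissible} now shows that $\sigma(\bv)\ge5$.

Let $\bv$ be the generic point of a variety $Y$ as in (c), and put $\Lambda=(T_\bv Y+\langle\bv\rangle)^\perp$. This subspace is defined over $k(Y)$ and has some codimension $e'\ge e$. Each component of $\mathcal L|_Y$ which dominates $Y$ is generically smooth over $Y$. So the vanishing of $\x\cdot d\bv$ shows that $\mathcal L_\bv$ is orthogonal to $T_\bv Y$. Consequently
\[\mathcal L_\bv\subset\Lambda\cap\Sing(C|_{\bv^\perp})\subset\Sing(C|_\Lambda).\]
In particular $e\le e'\le\sigma(\bv)\le j$. If $e=j=5$, then $\mathcal L_\bv=\Lambda$, which Lemma \ref{lem.admissible} forbids. This proves (b). Finally, Lemmas \ref{lem.kempf} and \ref{lem.mu}(b) give $h_{k(Y)}(C|_\Lambda)\le3(j-e')$, whence $h_{k(Y)}(C)\le e'+3(j-e')\le3j-2e$.
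\end{proof}

For the sieve we also fix a Noether normalisation. Put $e_j=\dim Y_j$. Since $\mathrm{SL}_n(\Z)$ is Zariski dense in $\mathrm{SL}_n$, there are unimodular coordinates $v_1,\dots,v_n$ in which every $Y_j$ is finite over the first $e_j$ coordinates. For $i\ge e_j$, the projection $Y_j^{(i)}$ of $Y_j$ to the first $i$ coordinates is then closed. For $i>e_j$, the coordinate $v_i$ satisfies on $Y_j$ a monic equation whose coefficients are polynomials in $v_1,\dots,v_{e_j}$.

\subsection{Uniformity in the coefficients}\label{sec.uniform}
We return to integral $\phi$. In the spirit of \cite{BDE} and \cite{Be}, call $C$ \emph{$P$-good} if it vanishes on no subspace of codimension $9$ spanned by integer vectors of size at most $(MP)^{A_0}$. Here $A_0=A_0(n)$ is the constant in the next lemma. If $h(C)\ge10$, then $C$ is $P$-good for all $P\ge1$.

\begin{lemma}\label{lem.good}
If $A_0$ is large enough, then every $P$-good form is admissible, and there is a positive integer $\Delta\le M^A$ with the following properties.

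(a) The objects of Section \ref{sec.strata} can be chosen over $\Z[1/\Delta]$, with $O(1)$ equations of degree $O(1)$ and height at most $M^A$. Modulo every prime $p\nmid\Delta$, the $\pi_\alpha$ and the Noether normalisation keep their defining properties, and Lemmas \ref{lem.admissible} and \ref{lem.strata}(a),(b) hold, with $O(1)$ exceptional values of $t$.

(b) For $1\le U\le P$ we have $\#\{\bu\in\Z^n:|\bu|\le U,\ \rk H(\bu)=\rho\}\ll U^{n-10+\rho}$.

(c) For $j\ge5$ and $p\nmid\Delta$, the integer points of $Y_j$ of size at most $P$ lie in $O(p^{(3j-10)/2})$ residue classes modulo $p$.
\end{lemma}

\begin{proof}
First let $C$ be admissible over a field $k$ of characteristic $0$. Let $(Y',e)$ be one of the pairs
\[(\{\rk H\le\rho\},\ n-10+\rho),\qquad(Y_j,\ (3j-10)/2).\]
By Lemmas \ref{lem.davenport} and \ref{lem.strata}(c), every irreducible $Y\subset Y'$ of dimension greater than $e$ has $h_{k(Y)}(C)\le9$. So on a dense open subset of $Y$ there are $n-9$ everywhere independent regular vector-valued functions, spanning a subspace on which $C$ vanishes. By Noetherian induction, $Y'$ is covered by finitely many such pieces and a closed set $Y^*$ of dimension at most $e$.

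Now let $S$ be an irreducible subvariety of the space of cubic polynomials over $\Q$, and consider its generic member over $k=\Q(S)$. If the cubic part is admissible, carry out all the above constructions over $k$. If not, choose a $k$-basis of a subspace of codimension $9$ on which it vanishes. These finitely many data extend over a non-empty open subscheme $\{G\ne0\}$ of the closure of $S$ over $\Z$, where $G$ is an integer polynomial in the coefficients. After shrinking this subscheme, smoothness, properness, isomorphisms, inclusions, and bounds for the dimensions and cardinalities of fibres all persist over it \cite[\S\S8, 9, 17.7]{EGA}.

By Noetherian induction, finitely many of the sets $S\cap\{G\ne0\}$ cover the space of cubic polynomials over $\Q$, and this list depends only on $n$. Given $\phi$, choose a set containing it and put $\Delta=6|G(\phi)|$. The functions which describe our subspaces come from a finite list, so their values at integer points of size at most $P$ have height at most $(MP)^A$. Hence, if $A_0$ is large, a $P$-good form is admissible, and all integer points of $Y'$ of size at most $P$ lie on $Y^*$. This gives (a). Since $Y^*$ has bounded degree, it also gives (b) and (c).
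\end{proof}

In Sections \ref{sec.sums} to \ref{sec.series} we assume that $C$ is $P$-good. For $p\nmid\Delta$ and $p\nmid\bv$ we write $\sigma_p(\bv)$ for the value of $\sigma$ at the reduction of $\bv$. Thus $5\le\sigma_p(\bv)\le\sigma(\bv)$.

\section{The exponential sums}\label{sec.sums}

For coprime $q,q'$ we have $f_{qq'}(\bv)=f_q(\overline{q'}\bv)f_{q'}(\overline q\bv)$. All our bounds at prime powers are unchanged when $\bv$ is multiplied by a unit, so they may simply be multiplied together.

\subsection{Hyperplane sections}
The next lemma is a Lefschetz theorem, of the kind that is obtained from the theory of singular support in \cite{BBGW}. The resolutions $\pi_\alpha$ allow a direct proof.

\begin{lemma}\label{lem.lefschetz}
Let $q$ be a power of a prime $p\nmid\Delta$, and let $\bw\in\F_q^{n+1}$ be non-zero. Then
\[\#X(\F_q)-q\,\#(X\cap\Pi_\bw)(\F_q)\ll q^{(n+\dim\mathcal N_\bw)/2}.\]
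\end{lemma}

\begin{proof}
Put $d=\dim\mathcal N_\bw$ and take a prime $\ell\ne p$. Let $\imath$ and $\jmath$ be the inclusions of $\Pi_\bw$ and of its complement in $\PP^n$. For an $\ell$-adic complex $\mathcal G$ on $\PP^n$ put
\[\mathcal K(\mathcal G)=\mathcal G\otimes R\jmath_*\Q_\ell,\qquad\mathcal C(\mathcal G)=\imath_*R\imath^!\mathcal K(\mathcal G).\]

We claim that $\mathcal C(\Q_{\ell,X})$ is supported on $\PP(\mathcal N_\bw)$. If $\pi:\widetilde Y\to Y$ is proper and is an isomorphism off a closed set $S$, then the maps $\Q_{\ell,Y}\to\Q_{\ell,S}$ and $R\pi_*\Q_{\ell,\widetilde Y}\to R\pi_*\Q_{\ell,\pi^{-1}S}$ have isomorphic cones. By induction, $\Q_{\ell,X}$ lies in the triangulated category generated by the complexes $R\pi_{\alpha*}\Q_\ell$. So it is enough to prove the claim for these. The projection formula gives $\mathcal K(R\pi_{\alpha*}\Q_\ell)=R\pi_{\alpha*}\pi_\alpha^*R\jmath_*\Q_\ell$. At a non-critical point above $\Pi_\bw$, a local equation of $\Pi_\bw$ defines a smooth map from $X_\alpha$ to $\A^1$. There $\pi_\alpha^*$ commutes with the formation of $R\jmath_*\Q_\ell$, by smooth base change. Away from $\PP(\mathcal N_\bw)$, the complex $\mathcal K(R\pi_{\alpha*}\Q_\ell)$ is therefore a direct image under $\jmath$, and it is killed by $R\imath^!$. This proves the claim.

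Now let $\mathcal G=\Q_{\ell,X}$, and consider the triangle $\mathcal C\to\mathcal K\to R\jmath_*\jmath^*\mathcal G$. The cohomology sheaves of $\mathcal K$ are $\Q_{\ell,X}$ in degree $0$ and $\Q_{\ell,X\cap\Pi_\bw}(-1)$ in degree $1$. Artin's theorem on affine morphisms \cite[XIV, 3.1]{SGA} shows that $R^a\jmath_*\jmath^*\mathcal G$ has support of dimension at most $n-1-a$, and that $X\setminus\Pi_\bw$ has no cohomology above degree $n-1$. Thus the support of $\mathcal H^a(\mathcal C)$ has dimension at most $\min(n-a,d-1)$, and this sheaf has no cohomology above degree $(n-a)+(d-1)$. Hence $\mathcal C$, and so also $\mathcal K$, has no hypercohomology above degree $n+d-1$.

By the trace formula, the quantity to be estimated is the alternating trace of Frobenius on the hypercohomology of $\mathcal K$. By Deligne's theorem \cite{Del}, the eigenvalues in degree $m$ have modulus at most $q^{(m+1)/2}$. Their number is $O(1)$ by \cite{Ka}.
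\end{proof}

\subsection{Square-full moduli}
Write a square-full number as $K=r^2s$ with $s$ square-free, so that $s\mid r$. With $\rk_p$ denoting the rank modulo $p$, put
\[g_s(\x)=\prod_{p\mid s}p^{-\frac12\rk_pH_\phi(\x)},\qquad\gamma_K(\x)=\1_{r\mid\phi(\x)}\,g_s(\x).\]

\begin{lemma}\label{lem.squarefull}
We have
\begin{equation}\label{eq.stationary}
|f_K(\bv)|\le\sum_{a\in(\Z/K\Z)^*}\E_\x\,\gamma_K(\x)\,\1_{\bv\equiv a\nabla\phi(\x)\bmod r}.
\end{equation}
For $p\nmid\Delta$ we have $\E g_p^2\ll p^{-7}$ and
\begin{equation}\label{eq.gamma}
\E\gamma_{p^\nu}\ll\begin{cases}p^{-9/2}&\nu=3,\\p^{-2}&\nu=4,\\p^{-11/2}&\nu\ge5\text{ odd},\\p^{-3}&\nu\ge6\text{ even}.\end{cases}
\end{equation}
There is a non-zero integer $c\ll M$ such that $\E\gamma_{p^\nu}\le3p^{(v_p(c)-\lfloor\nu/2\rfloor)/3}$ for all $p$ and all $\nu\ge2$.
\end{lemma}

\begin{proof}
For \eqref{eq.stationary} we may take $K=p^\nu$. The sum over $a$ in $f_K(\bv)$ vanishes unless $r\mid\phi(\x)$. Insert this condition, replace $\x$ by $\x+r\y$, and average over $\y$. Since $K\mid r^3$, the average has the same modulus as
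\[\E_\y\,e_{rs}\big((a\nabla\phi(\x)+\bv)\cdot\y\big)\,e_s\big(\tfrac a2\y^TH_\phi(\x)\y\big).\]
This vanishes unless $r\mid a\nabla\phi(\x)+\bv$. In that case it is a Gauss sum of modulus at most $g_s(\x)$.

Let $p\nmid\Delta$. By Lemma \ref{lem.admissible}, the points with $\rk_pH_\phi=\rho$ have density $O(p^{\rho-7})$, which gives the bound for $\E g_p^2$. Those which also satisfy $p\mid\phi$ have density $O(p^{-t})$, where $t=1$ for $\rho\ge7$ and $t=\max(2,7-\rho)$ for $\rho\le6$. In all cases $t+\rho/2\ge9/2$, which settles $\nu=3$. At a non-singular zero modulo $p$, each further power of $p$ dividing $\phi$ contributes a factor $p^{-1}$. The singular zeros with $\rk_pH_\phi=\rho$ have density $O(p^{-\max(5,7-\rho)})$, and $\max(5,7-\rho)+\rho/2\ge6$. The other cases of \eqref{eq.gamma} follow.

Finally, choose a bounded integer vector $\y$ with $c=C(\y)\ne0$. If $p^f$ divides $\phi(\x+t\y)=c\prod_{i=1}^3(t-\alpha_i)$, then $v_p(t-\alpha_i)\ge(f-v_p(c))/3$ for some $i$. This gives the last claim.
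\end{proof}

\subsection{Small exponents}

\begin{lemma}\label{lem.primes}
Let $p\nmid\Delta$ and $q\in\{p,p^2\}$. Then $f_q(\bv)\ll q^{(1-\sigma_p(\bv))/2}$ if $p\nmid\bv$, and $f_q(\bv)\ll p^{-3/2}$ if $p\mid\bv$.
\end{lemma}

\begin{proof}
We use two results of Hooley, as stated in \cite[Lemmas 2 and 3]{BHB}. For the first, let $n_m(t)$ count the $\x\in\F_{p^m}^n$ with $\phi(\x)=0$ and $\bv\cdot\x=t$. If there are real numbers $n_m$ and an integer $\kappa$ with $\sum_t|n_m(t)-n_m|^2\ll p^{\kappa m}$ for all $m\ge1$, then $\sum_{\phi(\x)=0}e_p(\bv\cdot\x)\ll p^{\kappa/2}$. The second says that a cubic form in $m$ variables over $\F_p$, with $p\ne3$ and singular locus of codimension at least $5$, has $p^{m-1}+O(p^{m-5/2})$ zeros.

Suppose that $p\nmid\bv$, and write $\sigma=\sigma_p(\bv)$. The number of points at infinity on $X\cap\Pi_{(t,\bv)}$ does not depend on $t$. By Lemmas \ref{lem.lefschetz} and \ref{lem.strata}(a) we may therefore take $\kappa=2n-1-\sigma$. Hence
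\[f_p(\bv)=p^{1-n}\sum_{\phi(\x)=0}e_p(\bv\cdot\x)\ll p^{(1-\sigma)/2}.\]
If $\x$ contributes to \eqref{eq.stationary} for $K=p^2$, then $\x$ determines $a$ modulo $p$, and $(1,\x)\in\mathcal N_{(t,\bv)}$ with $t=-\bv\cdot\x$. By Lemma \ref{lem.strata}(a) there are $O(p^{n-\sigma})$ such $\x$ modulo $p$. Thus $f_{p^2}(\bv)\ll p^{1-\sigma}$.

Applying Hooley's second result to $C$ and to the homogenisation of $\phi$, we find that
\begin{equation}\label{eq.count}
\#\{\x\in\F_p^n:\phi(\x)=0\}=p^{n-1}(1+O(p^{-3/2})).
\end{equation}
So $f_p(\0)\ll p^{-3/2}$. For $p\mid\bv$, \eqref{eq.stationary} and Lemma \ref{lem.admissible} give $f_{p^2}(\bv)\ll p^{2-5}$.
\end{proof}

\section{Two mean value estimates}

\subsection{Poisson summation}
The first estimate is modelled on Heath-Brown's average of square-full sums \cite[Lemma 14]{HB10}. We add a real variable and balance it against the modulus by means of the product formula.

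Let $r\ge1$ and $a$ be coprime integers, let $\tau\ge1$ and $b\ne0$ be real, and let $\z_0\in\Z^n$ and $\eta\in\R^n$. For $\x\in\Z^n$ and $\xi\in\R^n$ define
\begin{equation}\label{eq.P}
\mathcal P(\x,\xi)=\{\z\in\Z^n:\z\equiv a\nabla\phi(\x)+\z_0\bmod r,\ \ |\z-b\nabla\psi(\xi)-\eta|\le|b|\tau^{-1/2}\}.
\end{equation}

\begin{lemma}\label{lem.poisson}
Let $s'\mid r$, and let $g\ge0$ be a function on $\Z^n$ with period $s'$. Suppose that $1\le U\le P$, that $U\le r\tau^{1/2}/|b|$, and that $U^3\le r\tau^{1/2}/s'$. Then
\[\E_\x\,g(\x)\int_{|\xi|\le3}\#\mathcal P(\x,\xi)\,d\xi\ll M^Ar^\eps\|g\|_2U^{-10}.\]
\end{lemma}

\begin{proof}
Multiplying $a,b,\z_0,\eta$ by a positive integer coprime to $r$ does not decrease $\#\mathcal P$. Using a power of the least prime not dividing $r$, we may suppose that $U_0=r\tau^{1/2}/|b|$ satisfies $r^{-\eps}U\ll U_0\le U$.

Majorise the condition $|\xi|\le3$ by a Gaussian. Majorise the indicator function of $[-1,1]^n$, which detects the inequality in \eqref{eq.P}, by a non-negative Schwartz function whose Fourier transform is supported in $[-1,1]^n$. By Poisson summation in $\z$, our expression is $O(U_0^{-n}\sum_{|\bu|\le U}|G_1(\bu)G_2(\bu)|)$, where
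\[G_1(\bu)=\E_\x\,g(\x)e_r(a\bu\cdot\nabla\phi(\x)),\qquad G_2(\bu)=\int e^{-\pi\xi\cdot\xi}e_r(-b\bu\cdot\nabla\psi(\xi))\,d\xi.\]
The quadratic polynomials $\bu\cdot\nabla\phi$ and $\bu\cdot\nabla\psi$ have Hessians $H(\bu)$ and $H(\bu)/M$. Let $\rho=\rk H(\bu)$, and let $\Gamma$ be the absolute value of the product of the non-zero eigenvalues of $H(\bu)$. Diagonalising the Gaussian integral gives
\[|G_2(\bu)|^2\le(rM/|b|)^\rho\,\Gamma^{-1}.\]

Up to sign, $\Gamma$ is the sum of the principal $\rho\times\rho$ minors of $H(\bu)$. So it is a positive multiple of the product of the non-zero elementary divisors. Shifting $\x$ by $s'\y$, applying Cauchy's inequality and differencing once, we obtain
\[|G_1(\bu)|^2\le\|g\|_2^2\,\E_\y\1_{r\mid s'H(\bu)\y}\le\|g\|_2^2\,(s'/r)^\rho\,\Gamma.\]
Since $s'/|b|\le s'U/(r\tau^{1/2})\le U^{-2}$, it follows that $|G_1G_2|\le M^{n/2}\|g\|_2U^{-\rho}$. Lemma \ref{lem.good}(b) completes the proof.
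\end{proof}

\subsection{The geometric sieve}
The second estimate is a stratified form of Ekedahl's sieve \cite{Ek}, close to the one in \cite[\S2]{BBGW}.

Fix $j_0$ with $5\le j_0\le n$, an integer $m\ge1$, and numbers $D_j\ge1$ for $5\le j<j_0$. Put $D=\prod D_j$. For $\bv\in\Z^n$ with $|\bv|\le P$ and $\bv\notin Y_{j_0-1}$ let
\[W_m(\bv)=\sum_{(d_j)}\ \prod_{5\le j<j_0}d_j^{(1-j)/2}.\]
Here the $d_j\sim D_j$ are cube-free, they are coprime to each other and to $m\Delta$, and $\bv$ lies on $Y_j$ modulo every prime dividing $d_j$. For all other $\bv$ put $W_m(\bv)=0$.

\begin{lemma}\label{lem.sieve}
For $1\le T\le D^{1/3}$ and $\bv_1\in\Z^n$ we have
\[\sum_{|\z|\le2T}W_m(\bv_1+m\z)\ll(MP)^\eps\,T^{11/2}D^{-2}.\]
In particular $W_m(\bv)\ll(MP)^\eps D^{-2}$.
\end{lemma}

\begin{proof}
Write $T=D^t$ with $0\le t\le\frac13$, and use the coordinates of the Noether normalisation. We count the tuples $(\bv,(d_j))$ which occur. Let $i_j>e_j$ be the least index $i$ with $(v_1,\dots,v_i)\notin Y_j^{(i)}$. There are $O(1)$ possibilities for these indices, and we fix them.

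Choose $v_1,\dots,v_n$ in turn, and choose $d_j$ immediately after $v_{i_j}$. At that moment $\rad(d_j)$ must divide a known non-zero integer of size at most $(MP)^A$, namely the value of an equation of $Y_j^{(i_j)}$. So there are $O((MP)^\eps)$ choices for $d_j$.

If $e_j<i<i_j$ for some $j$, then $v_i$ is a root of a known monic polynomial and has $O(1)$ values. Otherwise we use the monic equations modulo the primes dividing the $d_j$ already chosen. They confine $v_i$ to $O((MP)^\eps)$ classes to a modulus which is coprime to $m$ and at least $\prod_{i_j<i}D_j^{1/2}$. The number of values of $v_i$ is then
\[\ll(MP)^\eps\Big(1+T\prod_{i_j<i}D_j^{-1/2}\Big)\ll(MP)^\eps\prod_{i_j\ge i}D_j^t.\]
In this second case, $i_j\ge i$ forces $i\le e_j$ or $i=i_j$. Altogether, the sum in the lemma is
\[\ll(MP)^\eps\prod_jD_j^{(e_j+1)t+(1-j)/2}.\]
By Lemma \ref{lem.strata}(b) we have $2e_j+6\le3j$. So each exponent is at most $\frac{11}2t-2$, as one checks at $t=0$ and $t=\frac13$.
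\end{proof}

\section{The non-zero frequencies}

The terms with $\bv\ne\0$ in \eqref{eq.delta} take the place of the minor arcs. In this section we assume that $P\ge(MZ)^{A_1}$, where $A_1$ is large in terms of $n$ and $\eps$. Powers of $M$ and $Z$ can then be absorbed into $P^\eps$. The same applies to bounded powers of the primes dividing $\Delta$, and to factors $O(1)$ for each prime dividing $q$.

\begin{lemma}\label{lem.minor}
We have
\[\sum_{q\ll Q}\sum_{\bv\ne\0}|f_q(\bv)J_{q/Q}(P\bv/q)|\ll P^{\eps-1/800}.\]
\end{lemma}

The proof occupies the rest of the section.

\subsection{The oscillatory integral}
Let $\alpha\in C_c^\infty(\R^d)$ have bounded derivatives, and let $\mathcal D$ be the $\frac16$-neighbourhood of its support. Let $\Phi$ be a real function whose derivatives of order at least $2$ are bounded on the $\frac13$-neighbourhood. For $\tau\ge1$ we have the standard estimate
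\begin{equation}\label{eq.phase}
\int\alpha(z)e(\tau\Phi(z))\,dz\ll_B\int_{\mathcal D}(1+\tau^{1/2}|\nabla\Phi(z)|)^{-B}\,dz.
\end{equation}
Indeed, the integral is an average over $z$ of integrals localised by a bump function of width $\tau^{-1/2}/6$ around $z$. In the variable $y$ of $z+\tau^{-1/2}y$, the phase is $\tau\Phi(z)+\tau^{1/2}\nabla\Phi(z)\cdot y$ plus a function with bounded derivatives, and we integrate by parts $B$ times. If the amplitude contains the factor $w$, we lose $Z^B$.

Split \eqref{eq.J} by a smooth partition of unity into pieces $J_{\lambda,\tau}$. Here $\frac12\tau\le|\theta|\le2\tau$ for $\tau=2,4,\dots$, and $|\theta|\le2$ for $\tau=1$. Put $\theta=\beta\tau$ and apply \eqref{eq.phase} in the variables $(\beta,\xi)$. By \eqref{eq.kappa},
\[J_{\lambda,\tau}(\bu)\ll\frac{P^\eps\tau}{(1+\lambda\tau)^B}\int_{\frac13\le|\beta|\le3}\int_{|\xi|\le3}\gamma_\infty(\xi)\Big(1+\tau^{1/2}\Big|\nabla\psi(\xi)-\frac{\bu}{\beta\tau}\Big|\Big)^{-B}d\xi\,d\beta,\]
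where $\gamma_\infty(\xi)=(1+\tau^{1/2}|\psi(\xi)|)^{-1}$. For $\tau=1$ this just says that $J_{\lambda,1}(\bu)\ll P^\eps(1+|\bu|)^{-B}$, which is clear. The last argument in the proof of Lemma \ref{lem.squarefull} works over $\R$ as well, and it gives
\begin{equation}\label{eq.gammainf}
\int_{|\xi|\le3}\gamma_\infty(\xi)\,d\xi\ll P^\eps\tau^{-1/6}.
\end{equation}

Now let $q\sim R$, $\lambda=q/Q$ and $\bu=P\bv/q$. Take $B$ large in terms of $n$ and $\eps$. Then the terms with $R\tau>QP^\eps$ or $|\bv|>R\tau P^{\eps-1}$ are negligible. In the remaining terms we have $P^{1-\eps}\le R\tau\le P^2$ and $|\bv|\le P$.

Substitute $V=q\beta\tau/P$ for $\beta$. The new variable lies in a range $|V|\asymp R\tau/P$ which is independent of $q$, and on which $|V|\ll P^\eps(R\tau)^{1/3}$. The last factor in the integral is bounded by a rapidly convergent sum of indicator functions of cubes. So Lemma \ref{lem.minor} will follow from the bound
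\begin{equation}\label{eq.goal}
\Sigma:=\tau\sum_{q\sim R}\ \sum_{0<|\bv|\le P}|f_q(\bv)|\int_{|\xi|\le3}\gamma_\infty(\xi)\,\1_{|\bv/V-\nabla\psi(\xi)-\eta_0|\le\tau^{-1/2}}\,d\xi\ll P^\eps(R\tau)^{-1/800},
\end{equation}
uniformly for such $V$ and for $\eta_0\in\R^n$.

\subsection{Factoring the modulus}
Fix the value $j_0=\sigma(\bv)$. Depending on $\bv$, write
\[q=q_0\,q_1\,K\prod_{5\le j<j_0}d_j,\]
where the prime powers $p^\nu\,\|\,q$ are distributed as follows.
\begin{itemize}
\item If $\nu\ge4$, then $p^\nu$ goes into $K$.
\item If $\nu\le2$, $p\nmid\Delta$ and $p\nmid\bv$, then $p^\nu$ goes into $q_0$ when $\sigma_p(\bv)=j_0$, and into $d_j$ when $\sigma_p(\bv)=j<j_0$.
\item All other prime powers go into $q_1$. Thus $\rad(q_1)\ge q_1^{1/3}$.
\end{itemize}
At the cost of a factor $P^\eps$ we fix dyadic ranges $q_0\sim R_0$, $q_1\sim R_1$, $K\sim R_2$ and $d_j\sim D_j$. Then $R\asymp R_0R_1R_2D$.

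By Lemma \ref{lem.primes}, the factors of $f_q(\bv)$ belonging to $q_0$ and $d_j$ are $O(P^\eps q_0^{(1-j_0)/2})$ and $O(P^\eps d_j^{(1-j)/2})$. The factor belonging to $q_1$ is bounded by a function of $\bv$ modulo $\rad(q_1)$ whose sum over all classes is $O(P^\eps\rad(q_1)^{-3/2})$. At primes with $\nu=3$ this follows from \eqref{eq.stationary} and \eqref{eq.gamma}. At primes with $\nu\le2$ and $p\mid\bv$ it follows from Lemma \ref{lem.primes}, and at primes dividing $\Delta$ it is trivial. Moreover
\begin{equation}\label{eq.q1}
\sum_{q_1\sim R_1}\rad(q_1)^{-3/2}\ll P^\eps R_1^{-1/6}.
\end{equation}

We exploit the condition $\bv\in Y_{j_0}$ through an auxiliary prime. Let
\[L=P^\eps+|V|(R_1R_2D\tau)^{-1/3}\ll P^\eps R_0^{1/3}.\]
Each number $\Delta q$ has $O(1)$ prime factors exceeding $L$. Hence there is a set of $O(1)$ primes $p_0$ with $L<p_0\ll L$, such that every $\Delta q$ is coprime to at least one of them. We may therefore fix such a prime and assume that $p_0\nmid\Delta q$. By Lemma \ref{lem.good}(c), the vector $\bv$ lies in one of $O(p_0^{(3j_0-10)/2})$ classes modulo $p_0$, and
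\begin{equation}\label{eq.q0}
p_0^{(3j_0-10)/2}\sum_{q_0\sim R_0}q_0^{(1-j_0)/2}\ll P^\eps R_0^{-1/6}.
\end{equation}

Now fix $q_0$, $q_1$, $K=r^2s$, the number $a$ in \eqref{eq.stationary}, and the class $\bv_0$ of $\bv$ modulo $m=p_0\rad(q_1)$. Write $\bv=\bv_0+m\z$. The congruence in \eqref{eq.stationary} and the inequality in \eqref{eq.goal} say that $\z$ lies in a set $\mathcal P(\x,\xi)$ of the shape \eqref{eq.P}, with $b=V/m$. By the choice of $L$,
\begin{equation}\label{eq.b}
|b|\le(DK\tau)^{1/3}.
\end{equation}
The remaining sum over $\bv$ and the $d_j$ is at most
\[\mathcal M=\E_\x\,\gamma_K(\x)\int_{|\xi|\le3}\gamma_\infty(\xi)\sum_{\z\in\mathcal P(\x,\xi)}W_{mr}(\bv_0+m\z)\,d\xi.\]
There are at most $K$ values of $a$, and Rankin's trick gives $\sum_{K\sim R_2}\rad(K)^{-1}\ll P^\eps$. In view of \eqref{eq.q1} and \eqref{eq.q0}, the bound \eqref{eq.goal} will follow from
\begin{equation}\label{eq.goal2}
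K\tau\mathcal M\ll P^\eps\rad(K)^{-1}(DK\tau)^{-1/800}.
\end{equation}

\subsection{Combining the two mean values}
Let $s_4$ be the product of the primes with $p^4\,\|\,K$, and put
\[E=r\tau^{1/2}/s,\qquad\omega=\E\gamma_K\int_{|\xi|\le3}\gamma_\infty(\xi)\,d\xi.\]
Then $K\tau=E^2s^3$ and $E\ge s_4$. The inequality \eqref{eq.b} reads $|b|\le r\tau^{1/2}(D/E)^{1/3}$. We may majorise $\gamma_K$ by $g_s$, which has period $s$, or by $g'=g_s\1_{s_4\mid\phi}$, which has period $ss_4$. By Lemma \ref{lem.squarefull},
\begin{equation}\label{eq.norms}
\|g_s\|_2\ll P^\eps s^{-7/2},\qquad\omega\ll\|g'\|_2\ll P^\eps s^{-7/2}s_4^{-1/2}.
\end{equation}

Any two points of $\mathcal P(\x,\xi)$ differ by $r\z'$ with $|\z'|\le2(D/E)^{1/3}$. So Lemma \ref{lem.sieve} gives
\begin{equation}\label{eq.first}
\mathcal M\ll P^\eps\omega D^{-2}\max(1,D/E)^{11/6}.
\end{equation}
If $D\le E$, we may instead bound $W_{mr}$ pointwise and apply Lemma \ref{lem.poisson} with $U=(E/D)^{1/3}$. We can always take $g=g_s$, and we can take $g=g'$ when $D\ge s_4$. This gives
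\begin{equation}\label{eq.second}
\mathcal M\ll P^\eps\|g\|_2D^{-2}U^{-10}=P^\eps\|g\|_2E^{-2}U^{-4}.
\end{equation}

\textbf{First case: $D<s_4$.} By \eqref{eq.second} we have $K\tau\mathcal M\ll P^\eps s^{-1/2}(E/s_4)^{-4/3}$. Here $\tau$ has exponent $-2/3$. A prime with $p^\nu\,\|\,K$ has exponent $-4/3$ if $\nu=4$, and exponent at most $3/2-2\nu/3$ if $\nu\ge5$. These exponents are at most $-1-\nu/400$.

\textbf{Second case: $D\ge s_4$.} We claim that
\[K\tau\mathcal M\ll P^\eps s^{9/10}s_4^{-3/10}\omega^{2/5}\min(1,E/D)^{1/6}.\]
If $D\ge E$, then \eqref{eq.first} reads $\mathcal M\ll P^\eps\omega E^{-2}(E/D)^{1/6}$, and we estimate $\omega^{3/5}$ by \eqref{eq.norms}. If $D\le E$, it reads $\mathcal M\ll P^\eps\omega E^{-2}U^6$. We then take the geometric mean of this bound and of \eqref{eq.second} for $g=g'$, with weights $\frac25$ and $\frac35$. This proves the claim.

By \eqref{eq.gammainf}, the variable $\tau$ contributes $\tau^{-1/15}$ to $s^{9/10}s_4^{-3/10}\omega^{2/5}$. By \eqref{eq.gamma}, a prime with $p^\nu\,\|\,K$ has exponent at most $-\frac{11}{10}$ for $\nu=4$, at most $-\frac{13}{10}$ for odd $\nu$, and at most $-\frac65$ for even $\nu\ge6$. By the last part of Lemma \ref{lem.squarefull}, its exponent is also at most $\frac9{10}-\frac{\nu-1}{15}$. We use the former bounds for $\nu\le40$ and the latter for $\nu>40$. Again the exponent is at most $-1-\nu/400$.

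In both cases we have shown that
\[K\tau\mathcal M\ll P^\eps\rad(K)^{-1}(K\tau)^{-1/400}\min(1,E/D)^{1/6}.\]
This implies \eqref{eq.goal2} at once if $D\le K\tau$. If $D>K\tau\ge E^2$, it does so because $E/D\le D^{-1/2}$. The proof of Lemma \ref{lem.minor} is complete.

\section{The singular series and the singular integral}\label{sec.series}

\subsection{Convergence}
The estimates needed for convergence are special cases of Lemma \ref{lem.poisson}.

\begin{lemma}\label{lem.convergence}
Let $q\le P^2$ and $|\theta|\le P^2$.

(a) We have $f_q(\0)\ll M^Aq^{\eps-1/6}\rad(q)^{-1}$.

(b) We have $\int w(\xi)e(\theta\psi(\xi))\,d\xi\ll(MZ)^A(1+|\theta|)^{-5/3}$.

(c) Let $I\subset[-2,2]$ be an interval, and let $w'$ be a fixed smooth function of the variables other than $\xi_i$, supported in $[-2,2]^{n-1}$. Then $\int\1_I(\xi_i)\,w'\,e(\theta\psi)\,d\xi\ll M^A\min(|I|,|\theta|^{-7/6})$.

Parts (b) and (c) also hold with $C/M$ in place of $\psi$.
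\end{lemma}

\begin{proof}
For $\nu\le3$ and $p\nmid\Delta$ we have $f_{p^\nu}(\0)\ll p^{-3/2}\le p^{-1-\nu/6}$, by Lemmas \ref{lem.squarefull} and \ref{lem.primes}. Let $K=r^2s$ be the part of $q$ with exponents $\nu\ge4$. Apply Lemma \ref{lem.poisson} with $\tau=b=1$, $\z_0=\0$, $\eta=-\nabla\psi(\0)$ and $U=(r/s)^{1/3}$. Keeping only $\z=\0$ and $\xi$ near $\0$, we deduce from \eqref{eq.stationary} that
\[f_K(\0)\ll M^AK^{1+\eps}s^{-7/2}(r/s)^{-10/3}.\]
Apart from the $\eps$, each prime has exponent at most $3/2-2\nu/3$ for odd $\nu$ and $-2\nu/3$ for even $\nu$. Both are at most $-1-\nu/6$, and (a) follows.

Now take $r=b=1$, $\tau=|\theta|\ge1$ and $U=\tau^{1/6}$. Lemma \ref{lem.poisson} shows that the set of $|\xi|\le3$ for which $\nabla\psi(\xi)$ lies in a given cube of side $\tau^{-1/2}$ has measure $O(M^A\tau^{-5/3})$. So (b) follows from \eqref{eq.phase}. If the $i$-th component of $\nabla\psi$ is left free, the measure is $O(M^A\tau^{1/2-5/3})$. So (c) follows from \eqref{eq.phase} in the other $n-1$ variables. The last assertion is the case $\phi=C$.
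\end{proof}

\subsection{Lower bounds}
We need $p$-adic zeros which are not too singular. The qualitative part of the next proof follows the case distinction of Davenport and Lewis \cite[\S2]{DL}. An explicit result for $n\ge15$ is given in \cite{Be}.

\begin{lemma}\label{lem.local}
There is a positive integer $\Delta_0\le M^A$, depending only on $C$, such that the following holds for every $p$ and every cubic polynomial $\phi'\in\Z_p[\x]$ with cubic part $C$.

(a) If $p\nmid\Delta_0$, then $\phi'$ has $p^{n-1}(1+O(p^{-3/2}))\ge\frac12p^{n-1}$ non-singular zeros modulo $p$.

(b) If $p\mid\Delta_0$ and $\phi'$ has a zero in $\Z_p^n$, then it has one with $v_p(\nabla\phi')\le Av_p(\Delta_0)$.
\end{lemma}

\begin{proof}
Consider the cubic forms whose singular locus has codimension at most $4$, or whose Hessian has generic rank at most $9$. They form a closed set, cut out in all characteristics by finitely many integer polynomials. One of these, say $G$, does not vanish at $C$. Let $\Delta_0=c_0!\,|G(C)|$, where $c_0$ is large in terms of $n$. Then (a) follows as in \eqref{eq.count}, because there are only $O(p^{n-5})$ singular zeros.

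Suppose that (b) fails for every $A$. Take counterexamples $(p_i,\phi'_i)$ with $A\to\infty$, all with the same $G$. Let $\mathcal R$ be a non-principal ultraproduct of the rings $\Z_{p_i}$. It is a valuation ring, and our sequence defines $\phi'\in\mathcal R[\x]$, with cubic part $C$ say, and a non-zero non-unit $\Delta_0\in\mathcal R$. Put $\mathfrak o=\mathcal R/\bigcap_m\Delta_0^m\mathcal R$. This is the ring of a non-trivial valuation on a field $k$ of characteristic $0$, and $G(C)\ne0$ in $k$. Quadratic forms in $5$ variables and cubic forms in $10$ variables have primitive zeros over every $\Z_p$ (see \cite{Le} for the latter). Hence they have non-trivial zeros over $k$.

We claim that $\phi'$ has a non-singular zero in $\mathfrak o^n$. Suppose not. Moving a zero to the origin, we have $\phi'=C+F$ for a quadratic form $F$. If $F=0$, then $C$ has a zero $\y\in\mathfrak o^n$ with $H(\y)\ne0$, since it involves at least $10$ essential variables. Moving $\y$ to the origin, we may thus assume that $F\ne0$.

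Suppose that $F(\y)=0\ne C(\y)$ for some $\y\in\mathfrak o^n$. After a small perturbation of $\y$, the number $t=-F(\y)/C(\y)$ is a non-zero element of $\mathfrak o$. It is a simple root of $\phi'(t\y)$, contrary to our assumption. So $C$ vanishes at all zeros of $F$ in $k^n$. Since $C$ is irreducible, these zeros are not dense in a component of $F=0$. Hence $F$ has no non-singular zero, and its rank is at most $4$. Now $\phi'$ vanishes on the radical of $F$. By assumption, $\nabla\phi'=\nabla C$ vanishes there too. This contradicts $G(C)\ne0$ and proves the claim.

The claim provides an $m$ and, for infinitely many $i$, a point at which $v_{p_i}(\nabla\phi'_i)\le mv_{p_i}(\Delta_0)$ and $v_{p_i}(\phi'_i)>2mv_{p_i}(\Delta_0)$. By Hensel's lemma, (b) holds for these $\phi'_i$ with $A=m$. This is the required contradiction.
\end{proof}

\begin{lemma}\label{lem.lower}
If $\phi$ satisfies the NCC, then $\mathfrak S(P)\gg M^{-A}$. If $w\ge1$ on $[-1,1]^n$, then $\mathfrak I_w(P)\gg M^{-1}$.
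\end{lemma}

\begin{proof}
The factor of $\mathfrak S(P)$ at $p$ equals $p^\nu\,\E\1_{p^\nu\mid\phi}$ for some $\nu\ge0$. By Lemma \ref{lem.local} and Hensel's lemma, it is at least $\max(\frac12,1-O(p^{-3/2}))$ if $p\nmid\Delta_0$, and at least $p^{-n(2Av_p(\Delta_0)+1)}$ if $p\mid\Delta_0$.

The Fej\'er kernel shows that $\mathfrak I_w(P)\gg P\,\mathrm{vol}\{|\xi|\le1:|C(\xi)|\le1/(2P)\}$. The function $C$ is odd, so it has a zero on every great circle of the unit sphere. Its gradient there is $O(M)$. Averaging over great circles, we find that the volume is $\gg(MP)^{-1}$.
\end{proof}

\section{Synthesis}

\subsection{The weighted count}

\begin{lemma}\label{lem.weighted}
There is $A_1=A_1(n)$ such that, if $P\ge(MZ)^{A_1}$ and $C$ is $P$-good, then
\[N_w(P)=\mathfrak S(P)\mathfrak I_w(P)P^{n-3}+O(P^{n-3-1/1000}).\]
\end{lemma}

\begin{proof}
By \eqref{eq.delta} and Lemma \ref{lem.minor}, only the terms with $\bv=\0$ remain. For $\lambda=q/Q$, the range $|\theta|>P^2$ in \eqref{eq.J} is negligible by \eqref{eq.kappa}. So Lemma \ref{lem.convergence}(b) gives $J_\lambda(\0)\ll P^\eps$. By Lemma \ref{lem.convergence}(a), the terms with $q>P$ contribute $O(P^{-1/8})$ to $\sum_qf_q(\0)J_{q/Q}(\0)$.

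For $q\le P$ we have $\lambda\le P^{-1/2}$. We compare $J_\lambda(\0)$ with
\[M\mathfrak I_w(P)=\int_{|\theta|\le MP}\Big(1-\frac{|\theta|}{MP}\Big)\int w(\xi)e(\theta C(\xi)/M)\,d\xi\,d\theta.\]
Since $\psi=C/M+O(P^{-1})$, the two integrands differ by $O(P^{-3/8})$ when $|\theta|\le P^{1/8}$. The other values of $\theta$ contribute $O(P^{\eps-1/12})$. Hence $J_\lambda(\0)=M\mathfrak I_w(P)+O(P^{\eps-1/12})$.

It remains to show that $\sum_{q\le P}f_q(\0)=\mathfrak S(P)+O(P^{-1/8})$, for which we argue as in \cite{BDE}. The moduli in the expansion of $\mathfrak S(P)$ are products of coprime prime powers at most $P$. Each splits into coprime factors $q'\in(P,P^2]$ and one factor at most $P$. By Lemma \ref{lem.convergence}(a) we have $|f_{q'}(\0)|\le q'^{-1/7}\rad(q')^{-1}$, with constant $1$. So all these moduli satisfy $f_q(\0)\ll P^\eps q^{-1/7}\rad(q)^{-1}$, and we sum this over $q>P$.
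\end{proof}

\subsection{Removing variables}
To make the exponent in Theorem \ref{thm.small} absolute, we use a regularisation argument of the kind introduced by Schmidt.

\begin{lemma}\label{lem.remove}
There is an absolute constant $n_0$ such that every rational cubic form with $h(C)\ge10$ satisfies $h(C|_W)\ge10$ for some coordinate subspace $W$ of dimension at most $n_0$.
\end{lemma}

\begin{proof}
In this proof, ``bounded'' means bounded by an absolute constant. Setting one variable to zero lowers $h$ by at most $1$, so we may assume that $h(C)=10$. Consider representations
\[C=L_1Q_1+\dots+L_aQ_a+C',\qquad a\le10,\]
where the $L_i$ lie in a space $U$ of rational linear forms and $C'\in\mathrm{Sym}^3U$. Let $V_0\subset\Q^n$ be the common kernel of $U$. We begin with $a=10$, $C'=0$ and $U=\langle L_1,\dots,L_{10}\rangle$.

Suppose that a non-trivial $\overline\Q$-combination of the $Q_i$ has rank at most $18$ on $V_0$. The conjugates of its coefficient vector span a rational subspace. So some non-trivial rational combination has rank at most $180$ on $V_0$, and hence rank at most $180+2\dim U$ on $\Q^n$. After a change of basis, this combination is $Q_a$. We adjoin its variables to $U$ and absorb $L_aQ_a$ into $C'$. After at most $10$ such steps, $\dim U$ is bounded and every non-trivial combination has rank at least $19$ on $V_0$.

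Choose $\dim U$ standard basis vectors spanning a complement of $V_0$. The projections of the other standard basis vectors form a basis of $V_0$. In this basis, the $19\times19$ minors of $\sum\lambda_iQ_i$ are forms of degree $19$ in $\lambda$ with no common non-trivial zero. A bounded number of them span all the others. Let $W$ be spanned by the complement and by the standard basis vectors involved in these minors. Then $\dim W$ is bounded, and every non-trivial combination of the $Q_i$ has rank at least $19$ on $W\cap V_0$.

Suppose that $C$ vanishes on a rational subspace $\Lambda$ of codimension at most $9$ in $W$. Let $\x\in\Lambda$ and $\y\in\Lambda\cap V_0$. The part of $C(\x+\y)$ which is quadratic in $\y$ is $\sum L_i(\x)Q_i(\y)$, and it must vanish. So this combination has rank at most $18$ on $W\cap V_0$. It follows that $L_i(\x)=0$ for all $i$, and then that $C'(\x)=0$. Thus $C$ vanishes on $\Lambda+V_0$, which has codimension at most $9$ in $\Q^n$. This is impossible.
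\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The form $C$ is $P$-good for every $P$. By Lemma \ref{lem.convergence}, the singular series converges absolutely, with $\mathfrak S\ll M^A$ and $\mathfrak S(P)=\mathfrak S+O(M^AP^{-1/8})$. By the same lemma, for smooth $w$ the limit $\mathfrak I_w=\lim\mathfrak I_w(P)$ exists, and $\mathfrak I_w(P)=\mathfrak I_w+O((MZ)^AP^{-2/3})$.

For $Z\ge2$ choose weights with $0\le w^-\le\1_{\mathcal B}\le w^+\le1$ which agree outside the $Z^{-1}$-neighbourhood of the boundary of $\mathcal B$. Their difference is bounded by a sum of $2n$ functions as in Lemma \ref{lem.convergence}(c), with $|I|\ll Z^{-1}$. So $\mathfrak I_{w^+}-\mathfrak I_{w^-}\ll M^AZ^{-1/7}$. By monotonicity, $\mathfrak I$ exists and lies between $\mathfrak I_{w^-}$ and $\mathfrak I_{w^+}$.

Since $N_{w^-}(P)\le N(P)\le N_{w^+}(P)$, the asymptotic formula follows from Lemma \ref{lem.weighted} with $Z=P^{1/(2A_1)}$. Under the NCC, Lemma \ref{lem.lower} gives $\mathfrak S>0$. In any fixed neighbourhood of a non-singular zero of $C$, the set where $|C|\le1/(2P)$ has measure at least a constant multiple of $1/P$. So $\mathfrak I>0$ under the stated condition.
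\end{proof}

Now fix a weight with $w\ge1$ on $[-1,1]^n$. Let $P=M^{A_2}$, where $A_2=A_2(n)$ is large. Lemmas \ref{lem.lower} and \ref{lem.weighted} show that $N_w(P)>w(\0)$ whenever $C$ is $P$-good and the NCC holds. Under these two assumptions,
\begin{equation}\label{eq.small}
\phi\text{ has an integer zero with }0<|\x|\le2M^{A_2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.small}]
Take $W$ from Lemma \ref{lem.remove}, and apply Lemma \ref{lem.local} to $C|_W$. Since $\dim W\le n_0$, its constant $A$ is absolute, and we may take it to be an integer. Let $p\mid\Delta_0$, and let $\x_p\in\Z_p^n$ be a zero of $\phi$. The polynomial $\phi(\x_p+\y)$, with $\y\in W$, has cubic part $C|_W$. After moving $\x_p$ along $W$, we may therefore assume that some partial derivative of $\phi$ in the direction of $W$ has valuation at most $Av_p(\Delta_0)$ at $\x_p$.

Choose $\x_0\in\Z^n$ with $|\x_0|\le\Delta_0^{2A+1}$ which is congruent to $\x_p$ modulo $p^{(2A+1)v_p(\Delta_0)}$ for all $p\mid\Delta_0$. The polynomial $\phi(\x_0+\y)$ on $W$ satisfies the NCC. This follows from Hensel's lemma for $p\mid\Delta_0$, and from Lemma \ref{lem.local}(a) for all other $p$. Its coefficients are bounded by a fixed power of $nM$, and it has at most $n_0$ variables. The theorem now follows from \eqref{eq.small}.
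\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.hom}]
Setting variables to zero, we may assume that $n=10$ and $C\ne0$. Let $P=M^{A_2}$. If $C$ is not $P$-good, then by definition it has a non-trivial zero of size at most $(MP)^{A_0}$. Otherwise \eqref{eq.small} applies to $\phi=C$, for which the NCC is trivial.
\end{proof}

\end{document}
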